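\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theor}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\B}{{\mathcal B}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\FF}{{\mathbb F}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The automorphism group of the Hecke graph\\ of vector bundles over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

A complex curve can be recovered from its moduli spaces of semistable vector bundles, and these spaces have no unexpected symmetries. Kouvidakis and Pantev \cite{KP} proved both facts for genus at least three, in every degree and every rank $r\ge2$. Their proof uses the moduli space as an algebraic variety, through its cotangent bundle. So do the later proofs in \cite{HR} and \cite{BGM}.

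A curve $C$ over a finite field $\FF_q$ gives a much poorer object. This is the bare set $\B_r(C)$ of isomorphism classes of rank $r$ bundles defined over $\FF_q$, on which the everywhere unramified automorphic forms for $GL_r$ live. It has no tangent spaces and no families, but it does carry the Hecke operators. For a closed point $x$ with residue field $\kappa(x)$, and for $1\le i\le r$, put
\[
t_{x,i}(E,F)=\#\{\,E_1\subset F \;:\; E_1\cong E,\ \ F/E_1\cong\kappa(x)^{\oplus i}\,\}.
\]
These integers make $\B_r(C)$ into a graph with labelled edges, the \emph{Hecke graph}; see \cite{Se}, \cite{Lo}. In this paper we show that the Torelli theorem and the description of the automorphisms already hold for this graph, without any extension of the ground field.

\begin{defi}
A Hecke isomorphism in rank $r$ from $C$ to $C'$ is a pair of bijections $\tau:\B_r(C)\to\B_r(C')$ and $\sigma:|C|\to|C'|$ such that
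\[
t_{\sigma x,i}(\tau E,\tau F)=t_{x,i}(E,F)\qquad\mbox{for all }x,\ i,\ E,\ F.
\]
\end{defi}

When $r=1$ the Hecke graph is a Cayley graph of the finitely generated group $\Pic(C)$. It records which divisors are linearly equivalent. Thus it gives the multiplicative group of the function field modulo constants, and it gives no direct access to addition.

In every rank, an isomorphism of schemes $\alpha:C\to C'$ and a line bundle $M$ on $C'$ define a Hecke isomorphism $E\mapsto\alpha_*E\otimes M$, $x\mapsto\alpha(x)$. Our main theorem says that from rank two on these account for every $\tau$.

\begin{theor}\label{main}
There is a finite set $\mathcal E$ of triples of integers with the following property. Let $C$ be a curve of genus $g\ge2$ over $\FF_q$, let $r\ge2$, and assume $(q,g,r)\notin\mathcal E$. Let $(\tau,\sigma)$ be a Hecke isomorphism in rank $r$ from $C$ to any curve $C'$ over any finite field. Then there are an isomorphism $\alpha:C\to C'$ and a line bundle $M$ on $C'$ such that
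\[
\tau(E)=\alpha_*E\otimes M\qquad\mbox{for all }E\in\B_r(C),
\]
and $\sigma(x)=\alpha(x)$ for all closed points $x$ of degree at most $\max(r,g-2)$.
\end{theor}

In particular, the symmetries of the Hecke graph permute its vertices through the group $\Pic(C)\rtimes\Aut(C)$. The map $E\mapsto E^\vee$ of \cite{KP} is absent because it reverses the edges. The theorem is uniform in all three parameters. For instance, it applies in rank two to every curve of large genus over $\FF_2$, including curves with no rational point.

Let $\A_r(C)$ be the space of finitely supported complex functions on $\B_r(C)$. Under pointwise multiplication its primitive idempotents are the delta functions. So Theorem \ref{main} contains a Torelli theorem for automorphic functions.

\begin{theor}\label{torelli}
With finitely many exceptions, a global function field $K$ of genus at least two is determined up to isomorphism by the algebra of finitely supported functions on
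\[
GL_2(K)\backslash GL_2(\mathbb A_K)/GL_2(\widehat{\OO}_K)
\]
together with its Hecke operators $T_{x,1},T_{x,2}$, where $x$ runs over an abstract index set.
\end{theor}

If all ranks are used at once, there are no exceptions. The \emph{Hall number} of three coherent sheaves $E,F,G$ is the number of subsheaves of $G$ that are isomorphic to $E$ and have quotient isomorphic to $F$.

\begin{theor}\label{hall}
Let $C$ and $C'$ be curves over finite fields, with $C$ of genus at least two. Every bijection between their sets of isomorphism classes of coherent sheaves that preserves all Hall numbers has the form $E\mapsto\alpha_*E\otimes M$, for an isomorphism $\alpha:C\to C'$ and a line bundle $M$ on $C'$.
\end{theor}

\begin{rem}
Theorem \ref{main} falls short of a complete answer in two respects. We have not computed $\mathcal E$, and we do not know whether it can be taken to be empty. We also do not determine $\sigma$ on points of large degree.
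\end{rem}

A curve over a finite field is known to be determined by several other discrete invariants:
\begin{itemize}
\item the absolute Galois group of its function field \cite{Uc}, or, in genus at least two, its fundamental group \cite{Mo};
\item its abelian $L$-series, when ramified characters are allowed \cite{CS};
\item up to Frobenius twists and, in some versions, inseparable isogeny, its unramified abelian data over all extensions of the constant field \cite{BKT}, \cite{Zi}, \cite{BV}.
\end{itemize}
Theorem \ref{torelli} uses one rank, one constant field and no ramification. The Hall algebra of a curve is described in \cite{Ka} and \cite{KSV} in terms of cusp forms and Rankin--Selberg $L$-functions. Theorem \ref{hall} says that this algebra with its standard basis determines the category of sheaves, together with the action of its autoequivalences on objects.

The proof begins, like that of \cite{KP}, by abelianizing the given isomorphism. The role of the spectral Pryms is played here by the very unstable bundles, which are sums of line bundles. Eisenstein series carry the information from there to the whole graph. Next we attach bundles to linear subspaces of a complete linear system. This shows that $\sigma$ preserves pencils of divisors of degree at most $\max(2g-2,r+g)$.

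Recovering a field from the projective structure of its linear systems is an idea of Bogomolov and Tschinkel \cite{BT}; see also \cite{KLOS}. The main difficulty here is that this structure is known only in low degree, over a field that may be very small. We overcome it by transporting linear structures along paths in the group of divisors, and reading the resulting holonomy in residue fields. Testing identities in residue fields goes back to Uchida \cite{Uc}. Cusp forms enter only at the end, to identify $\tau$.

In the first section we collect the elementary invariants of the Hecke graph and a lemma on Eisenstein series. The second section carries out the abelianization, and the third treats linear systems. In the fourth we construct $\alpha$. The fifth section completes the proof of Theorem \ref{main}, and the sixth deduces Theorem \ref{hall}.

\bigskip
\noindent{\bf Notation and Conventions}

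\medskip\noindent
A curve is smooth, projective and geometrically connected over its finite field of constants $k$. Isomorphisms of curves are isomorphisms of schemes. A prime marks the objects attached to $C'$. We assume throughout that $C$ has genus $g\ge2$.

\smallskip\noindent
$K$, $\omega$, $h$\,: the function field, the canonical bundle and the order of $\Pic^0(C)$.\\
$|C|$\,: the set of closed points, also called places; $q_x=\#\kappa(x)$.\\
$|A|$\,: the finite projective space of effective divisors over $k$ in the class $A$.\\
$\LL(D)$\,: the space of $f\in K$ with $f=0$ or $\dv f+D\ge0$.\\
$\deg f$\,: the degree of the divisor of poles of $f\in K$.\\
$\hom(E,F)=\dim_k\Hom(E,F)$.\\
$\delta_E\in\A_r(C)$\,: the characteristic function of $E$; we put $\tau_*\delta_E=\delta_{\tau E}$.\\
$E<_DF$\,: $E$ and $F$ have the same rank, and there is an injection $E\to F$ whose determinant has divisor $D$.

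\section{The Hecke graph}

\subsection{First invariants}

Let $(\tau,\sigma)$ be a Hecke isomorphism in rank $r\ge2$. Extend $\sigma$ additively to divisors. We have $E<_DF$ exactly when $E$ is joined to $F$ by an increasing chain of edges of types $(x,1)$ whose labels $x$ add up to $D$. Hence
\begin{equation}\label{order}
E<_DF\quad\Longleftrightarrow\quad\tau E<_{\sigma D}\tau F .
\end{equation}
The edges of type $(x,r)$ give $\tau(E(x))=(\tau E)(\sigma x)$.

\begin{lem}\label{first}
\begin{enumerate}
\item We have $q'=q$ and $g'=g$, and $\sigma$ preserves degrees.
\item The map $\sigma$ induces an isomorphism $\Pic(C)\to\Pic(C')$ which preserves $h^0$ and $h^1$ and sends $\omega$ to $\omega'$.
\item The numbers $\deg\tau E-\deg E$ and $\#\Aut(\tau E)/\#\Aut(E)$ do not depend on $E$.
\end{enumerate}
\end{lem}

\begin{proof}
The sum $\sum_Et_{x,1}(E,F)$ equals $1+q_x+\dots+q_x^{r-1}$, so $q_{\sigma x}=q_x$. A curve over a finite field has a divisor of degree one, so the $q_x$ generate the group $q^{\mathbb Z}$. Hence $q'=q$ and degrees are preserved. The zeta functions of the two curves then agree, and so do the genera.

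Suppose $\det E\cong\det F$, and fix $x$. The bundles $E$ and $F$ are isomorphic on the affine curve $C\setminus\{x\}$. For large $N$ we therefore have both $E(-Nx)<_{rNx}E$ and $E(-Nx)<_{rNx}F$. By (\ref{order}), $\det\tau E\cong\det\tau F$. The same holds for $\tau^{-1}$. So $\tau$ induces a bijection $\bar\tau:\Pic(C)\to\Pic(C')$, and $\bar\tau(L(x))=\bar\tau(L)(\sigma x)$.

It follows that $D$ is principal if and only if $\sigma D$ is, and that $\deg\tau E-\deg E$ is constant. Since $\sigma$ maps $|A|$ bijectively onto $|\sigma A|$, it preserves $h^0$. The rest of (2) follows from Riemann--Roch.

Injections $E\to F$ with cokernel $\kappa(x)$ correspond bijectively to injections $F(-x)\to E$ with cokernel $\kappa(x)^{\oplus(r-1)}$. Thus
\[
t_{x,1}(E,F)\,\#\Aut(E)=t_{x,r-1}(F(-x),E)\,\#\Aut(F).
\]
So the ratio in (3) is constant along edges of type $(x,1)$. These edges connect any two bundles, because any two bundles of rank $r$ have a common subsheaf of rank $r$.
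\end{proof}

\subsection{Eisenstein series}

Define operators on functions on $\B_r(C)$ by $T_{x,0}=1$ and
\[
(T_{x,i}f)(F)=\sum_Et_{x,i}(E,F)f(E).
\]
They commute and preserve $\A_r(C)$. The operator $T_{x,r}$ sends $\delta_E$ to $\delta_{E(x)}$, so it is invertible.

For $f_1\in\A_a(C)$ and $f_2\in\A_b(C)$ put
\[
(f_1*f_2)(G)=\sum_{G_1\subset G}f_1(G_1)\,f_2(G/G_1),
\]
where $G_1$ runs over the subbundles of rank $a$. This product is associative and takes values in $\A_{a+b}(C)$. It satisfies the standard rule (compare \cite{Ka})
\begin{equation}\label{leibniz}
T_{x,i}(f_1*f_2)=\sum_{c+e=i}q_x^{c(b-e)}\;T_{x,c}f_1*T_{x,e}f_2 .
\end{equation}
Indeed, $q_x^{c(b-e)}$ is the number of subspaces of the fiber $G_x$ that meet $G_{1,x}$ in a given subspace of codimension $c$ and have a given image of codimension $e$ in $(G/G_1)_x$.

\begin{lem}\label{propagate}
Let $r=r_1+\dots+r_s$. Let $(\tau,\sigma)$ and $(\tau_j,\sigma)$ be Hecke isomorphisms in ranks $r$ and $r_j$, with the same $\sigma$. Fix a place $x$ and bundles $E_j$ of ranks $r_j$. Consider the identity
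\begin{equation}\label{mult}
\tau_*(\delta_{E_1}*\dots*\delta_{E_s})=\delta_{\tau_1E_1}*\dots*\delta_{\tau_sE_s}.
\end{equation}
If it holds with every $E_j$ replaced by $E_j(-jNx)$, for all large $N$, then it holds as written.
\end{lem}

\begin{proof}
Put $P_r(z)=\sum_iq_x^{-i(r-i)/2}T_{x,i}z^i$. Then (\ref{leibniz}) reads
\[
P_{a+b}(z)(f_1*f_2)=P_a(q_x^{b/2}z)f_1*P_b(q_x^{-a/2}z)f_2 .
\]
Let $V=\bigotimes_j\A_{r_j}(C)$. The product map $V\to\A_r(C)$ intertwines $P_r(z)$ with a polynomial $Q(z)=\prod_jP_{r_j}(c_jz)$. Here the $j$-th factor acts on $\A_{r_j}(C)$, and $c_j$ is a power of $q_x^{1/2}$.

Let $R$ be the algebra of operators on $V$ generated by the coefficients of $Q$ and the inverse of its leading coefficient. All factors of $Q$ have constant term $1$, so their coefficients are integral over $R$. So are the inverses of their leading coefficients, because the product of these leading coefficients is a unit of $R$.

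Let $u$ be the operator on $V$ that twists the $j$-th bundle by $-jx$ for every $j$. By the above, $u^{-1}$ is integral over $R$. Hence $1\in Ru+\dots+Ru^l$ for some $l$. The tensors that satisfy the linear extension of (\ref{mult}) form an $R$-submodule of $V$. If this submodule contains $u^Nv$ for all large $N$, then it contains $v$, by descending induction on $N$.
\end{proof}

\section{The abelianization of a Hecke isomorphism}

\subsection{Steep bundles}

A \emph{flag of type} $(L_1,\dots,L_r)$ in $E$ is a chain of subbundles $0=E_0\subset\dots\subset E_r=E$ with line bundles $E_i/E_{i-1}\cong L_i$. The function $\delta_{L_1}*\dots*\delta_{L_r}$ counts such flags.

The numbers $\deg L_i-\deg L_{i+1}$ are the \emph{gaps} of the sequence $(L_i)$. We call the sequence, and the bundle $\bigoplus L_i$, \emph{$R$-steep} if all gaps exceed $R$. \emph{Steep} means $(2g-2)$-steep. A flag of steep type splits, and it is the Harder--Narasimhan filtration. So for steep sequences
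\begin{equation}\label{steep}
\delta_{L_1}*\dots*\delta_{L_r}=\delta_{L_1\oplus\dots\oplus L_r}.
\end{equation}

\begin{defi}
A Hecke isomorphism is normalized if $\tau(\bigoplus L_i)=\bigoplus\sigma L_i$ for every steep sequence. In rank one this means $\tau L=\sigma L$ for all $L$.
\end{defi}

Suppose $(\tau,\sigma)$ is normalized, and let $(L_i)$ be any sequence. By (\ref{steep}) and Lemma \ref{propagate}, a bundle $E$ has a flag of type $(L_i)$ if and only if $\tau E$ has a flag of type $(\sigma L_i)$.

\begin{prop}\label{normalize}
Let $(\tau,\sigma)$ be a Hecke isomorphism in rank $r\ge2$. There is a line bundle $M$ on $C'$ such that $E\mapsto\tau E\otimes M^{-1}$ is normalized.
\end{prop}

\begin{proof}
Choose a finite set $\Sigma$ of places that generates $\Pic(C)$. Put
\[
R=2g-2+\max_{x\in\Sigma}\deg x .
\]

\emph{Step 1. There is an $R$-steep bundle $F$ such that $\tau F$ is $R$-steep.}
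Every bundle has a flag with all gaps at least $-2g$. To see this, choose each $L_i$ of maximal degree in $E/E_{i-1}$, and apply Riemann--Roch to the rank two subquotients.

The number of bundles having such a flag with prescribed degrees is bounded independently of the degrees. This is because $\Pic^0(C)$ is finite and the numbers $h^1(L_i\otimes L_j^{-1})$, for $i<j$, are bounded. Moreover $\Aut(E)$ contains $1+\Hom(L_r,L_1)$. So $\#\Aut(E)\le q^N$ forces all gaps to be $O(N)$.

Now consider the bundles of a fixed degree with $\#\Aut(E)\le q^N$. Those that are not $R$-steep have a gap in $[-2g,R]$, so there are $O(N^{r-2})$ of them. The number of $R$-steep ones is at least a positive constant times $N^{r-1}$ for large $N$. The same holds on $C'$. The claim follows from Lemma \ref{first}(3).

\emph{Step 2. Moving in the steep region.}
Write $F=\bigoplus F_i$ and $\tau F=\bigoplus(\sigma F_i\otimes M_i)$, with the summands in order of decreasing degree. This defines line bundles $M_i$ on $C'$. We claim that for every sequence $(L_i)$
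\begin{equation}\label{flags}
\tau_*(\delta_{L_1}*\dots*\delta_{L_r})=\delta_{\sigma L_1\otimes M_1}*\dots*\delta_{\sigma L_r\otimes M_r}.
\end{equation}

Let $\bigoplus L_i$ be $R$-steep, and let $x\in\Sigma$. A subsheaf with quotient $\kappa(x)$ is the kernel of a functional on the fiber at $x$. Let $L_i$ be the first summand on which this functional is nonzero. The kernel has a flag of the steep type $(L_1,\dots,L_i(-x),\dots,L_r)$, so it is the corresponding direct sum. Exactly $q_x^{r-i}$ subsheaves arise in this way. These multiplicities are distinct for distinct $i$.

Consequently the equality $\tau(\bigoplus L_i)=\bigoplus(\sigma L_i\otimes M_i)$ persists when one $L_i$ is replaced by $L_i(-x)$, provided both sides are $R$-steep before the replacement.

Now let $(L_i)$ be arbitrary, and fix $x\in\Sigma$. The group $\Pic(C)/\mathbb Zx$ is finite. Hence there are an integer $N_0$ and effective divisors $D_i$ supported on $\Sigma$ with $L_i(-iN_0x)\cong F_i(-D_i)$.

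For large $N$, pass from $(F_i)$ to $(L_i(-iNx))$ by subtracting one place of $\Sigma$ at a time. Do all the subtractions from the last summand first, then those from the previous one, and so on. Each gap first increases and then decreases to its final value, which is large. So all intermediate sequences are $R$-steep, on $C$ and on $C'$. By (\ref{steep}), identity (\ref{flags}) holds for $(L_i(-iNx))$. Lemma \ref{propagate} now gives it for $(L_i)$.

\emph{Step 3. The $M_i$ are all isomorphic.}
Fix $i$ and put $N=M_i\otimes M_{i+1}^{-1}$. Given $A\in\Pic(C)$, take a sequence with $L_i\otimes L_{i+1}^{-1}=A$ and with all other gaps very large. The bundles with a flag of this type are the sums $L_1\oplus\dots\oplus E\oplus\dots\oplus L_r$, where $E$ is an extension of $L_{i+1}$ by $L_i$.

A nonsplit extension has smaller $\hom(L_{i+1},E)$ than the split one. So there is exactly one such bundle if and only if $H^1(A)=0$. By (\ref{flags}) and Lemma \ref{first}(2), every $A'\in\Pic(C')$ satisfies
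\[
H^1(A')=0\quad\Longleftrightarrow\quad H^1(A'\otimes N)=0 .
\]
Taking $A'=\omega'$ and $A'=\omega'\otimes N^{-1}$, we see that $N^{-1}$ and $N$ both have nonzero sections. So $N$ is trivial, and $M=M_1$ has the required property.
\end{proof}

\subsection{Passing to lower rank}

\begin{prop}\label{descent}
Let $(\tau,\sigma)$ be normalized in rank $r=a+b$, with $a,b\ge1$. There are normalized Hecke isomorphisms $(\tau^+,\sigma)$ and $(\tau^-,\sigma)$ in ranks $a$ and $b$ such that
\[
\tau_*(\delta_E*\delta_F)=\delta_{\tau^+E}*\delta_{\tau^-F}\qquad\mbox{for all }E\in\B_a(C),\ F\in\B_b(C).
\]
\end{prop}

\begin{proof}
For an integer $c$, let $U_c$ be the set of rank $a$ bundles that have a flag whose quotients all have degree greater than $c+2g-2$. Let $V_c$ be the set of rank $b$ bundles that have a flag whose quotients all have degree at most $c$.

The set $V_c$ is stable under passing to subsheaves of full rank. The set $U_c$ is stable under passing to larger bundles of the same rank. For $E\in U_c$ and $F\in V_c$ we have $\Hom(E,F)=0$ and $\Ext^1(F,E)=0$. Hence $E\oplus F$ determines $E$ and $F$, and $\delta_E*\delta_F=\delta_{E\oplus F}$.

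Since $\tau$ preserves types of flags, we have $\tau(E\oplus F)=E'\oplus F'$. Here $E'\in U'_c$ and $F'\in V'_c$ have flags whose types correspond under $\sigma$ to those of $E$ and $F$. In particular they have the same degrees as $E$ and $F$.

Let $F_1\subset F$ be a subsheaf of full rank, and write $\tau(E\oplus F_1)=E_1'\oplus F_1'$. By (\ref{order}) there is an injection $E_1'\oplus F_1'\to E'\oplus F'$. It maps $E_1'$ into $E'$, and the degrees agree, so $E_1'\cong E'$. Any two members of $V_c$ have a common subsheaf of full rank. So $E'$ does not depend on $F$.

In the same way $F'$ does not depend on $E$: one uses a bundle containing two given members of $U_c$, and the induced map on the second summands. The results are compatible as $c$ varies. This defines $\tau^+E=E'$ and $\tau^-F=F'$ on all bundles. The same construction for $\tau^{-1}$ gives the inverse maps.

For $E_1,E\in U_c$ and $F_1,F\in V_c$, the count that proves (\ref{leibniz}) gives
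\[
t_{x,i}(E_1\oplus F,E\oplus F)=q_x^{ib}\,t_{x,i}(E_1,E),\qquad
t_{x,i}(E\oplus F_1,E\oplus F)=t_{x,i}(F_1,F).
\]
So $(\tau^\pm,\sigma)$ are Hecke isomorphisms. They preserve types of flags, so they are normalized. The asserted identity holds for $E\in U_c$ and $F\in V_c$, and it holds in general by Lemma \ref{propagate}.
\end{proof}

\begin{cor}\label{homs}
Let $(\tau,\sigma)$ be normalized in rank $r\ge2$. Then $\hom(\tau E,\OO)=\hom(E,\OO)$ and $h^0(\tau E)=h^0(E)$ for all $E$. Moreover
\[
\tau(\omega\oplus\OO^{\oplus(r-1)})=\omega'\oplus\OO^{\oplus(r-1)} .
\]
\end{cor}

\begin{proof}
Sort the nonzero maps $E\to\OO$ by their images. This shows that the number of lines in $\Hom(E,\OO)$ is
\[
\sum_{D\ge0}\ \sum_{F\in\B_{r-1}(C)}(\delta_F*\delta_{\OO(-D)})(E).
\]
By Proposition \ref{descent} this number is preserved. The argument for $h^0$ is the same.

The bundle $\tau(\omega\oplus\OO^{\oplus(r-1)})$ has a flag of type $(\omega',\OO,\dots,\OO)$, and it has $g+r-1$ independent sections. So at each step of the flag the section $1$ of the quotient lifts. Hence the flag splits.
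\end{proof}

\section{Linear systems}

From now on we put
\[
d=\max(2g-2,\;r+g).
\]
For a bundle $G$ of rank $r$, consider the set of divisors
\[
I(G)=\{\,D\;:\;G<_D\omega\oplus\OO^{\oplus(r-1)}\,\}\ \subset\ |\omega\otimes\det G^{-1}| .
\]

\begin{lem}\label{subspaces}
\begin{enumerate}
\item If $\hom(G,\OO)=r-1$, then $I(G)$ is a linear subspace, possibly empty.
\item Let $A$ be a line bundle, and let $\Lambda\subset H^0(A)$ be a subspace of codimension at most $r-1$. Assume that $\Lambda$ contains no subspace $t\cdot H^0(\omega)$ with $0\ne t\in H^0(A\otimes\omega^{-1})$. Then there is a bundle $G$ of rank $r$ with $\hom(G,\OO)=r-1$ and $I(G)=\mathbb P(\Lambda)\subset|A|$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $(\psi,\psi_1,\dots,\psi_{r-1}):G\to\omega\oplus\OO^{\oplus(r-1)}$ be injective. The $\psi_i$ are linearly independent, so they form a basis of $\Hom(G,\OO)$. Hence $\psi_1\wedge\dots\wedge\psi_{r-1}$ is the same for all injections, up to a constant. Therefore $I(G)$ is the projectivized image of the linear map $\psi\mapsto\psi\wedge\psi_1\wedge\dots\wedge\psi_{r-1}$.

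(2) By Serre duality $H^1(\omega\otimes A^{-1})=H^0(A)^\vee$. Choose $e_1,\dots,e_{r-1}$ spanning the annihilator of $\Lambda$. They define an extension
\[
0\longrightarrow\omega\otimes A^{-1}\longrightarrow G\longrightarrow\OO^{\oplus(r-1)}\longrightarrow0 .
\]
A map $t:\omega\otimes A^{-1}\to\OO$ extends to $G$ exactly when all $te_i$ vanish in $H^1(\OO)$. This means $t\cdot H^0(\omega)\subset\Lambda$, which forces $t=0$. So $\hom(G,\OO)=r-1$.

The linear map in (1) is now the restriction of $\psi$ to $\omega\otimes A^{-1}$. A map $s:\omega\otimes A^{-1}\to\omega$ extends to $G$ exactly when all $se_i$ vanish in $H^1(\omega)$, that is, when $s\in\Lambda$.
\end{proof}

\begin{prop}\label{lines}
Let $(\tau,\sigma)$ be a Hecke isomorphism in rank $r\ge2$. If $\deg A\le d$, then $\sigma:|A|\to|\sigma A|$ maps lines onto lines.
\end{prop}

\begin{proof}
By Proposition \ref{normalize} we may assume that $(\tau,\sigma)$ is normalized. By (\ref{order}) and Corollary \ref{homs}, we have $I(\tau G)=\sigma I(G)$ and $\hom(\tau G,\OO)=\hom(G,\OO)$. So if $\Lambda$ is as in Lemma \ref{subspaces}(2), then $\sigma\mathbb P(\Lambda)$ is a linear subspace. It has the same number of points as $\mathbb P(\Lambda)$, hence the same dimension.

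Suppose $\deg A\le2g-2$. Then $H^0(A\otimes\omega^{-1})=0$ unless $A=\omega$. In both cases the lemma applies to every hyperplane. So $\sigma$ preserves hyperplanes, and hence lines.

Suppose $2g-2<\deg A\le r+g$. Then $h^0(A)\le r+1$, so a pencil $\Lambda$ has codimension at most $r-1$. The lemma applies to it unless $g=2$ and $\mathbb P(\Lambda)=D+|\omega|$ for an effective divisor $D$. In that case its image is the line $\sigma D+|\omega'|$.
\end{proof}

The fundamental theorem of projective geometry \cite[Chapter II]{Ar} now gives the following.

\begin{cor}\label{lift}
Let $D$ be a divisor with $\deg D\le d$ and $h^0(D)\ge3$. There is a bijection $\varphi_D:\LL(D)\to\LL(\sigma D)$, semilinear over an isomorphism $k\to k'$, such that
\[
\dv\varphi_D(s)=\sigma\dv s\qquad\mbox{for all }s\ne0 .
\]
It is unique up to a constant factor. We call it a lift of $\sigma$ on $\LL(D)$.
\end{cor}

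\section{Recovering the curve}

\begin{prop}\label{curve}
For all but finitely many triples $(q,g,r)$ with $g,r\ge2$, the following holds. For every Hecke isomorphism $(\tau,\sigma)$ in rank $r$ there is an isomorphism $\alpha:C\to C'$ that agrees with $\sigma$ on $\Pic(C)$ and on all places of degree at most $d-g=\max(r,g-2)$.
\end{prop}

\subsection{A reduction and two estimates}

\begin{lem}\label{upgrade}
Suppose that an isomorphism $\alpha:C\to C'$ agrees with $\sigma$ on $\Pic(C)$, and on all members of one complete linear system $|A|$ of degree $d$. Then it agrees with $\sigma$ on all places of degree at most $d-g$.
\end{lem}

\begin{proof}
Put $\pi=\alpha^{-1}\sigma$, and let $\deg x\le d-g$. By Riemann--Roch there is a divisor $D\in|A-x|$. Since $\pi x\sim x$, both $x+D$ and $\pi x+D$ lie in $|A|$. So both are fixed by $\pi$, and so is their difference. This gives $\pi^2x+x=2\pi x$, whence $\pi x=x$.
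\end{proof}

We shall construct such $\alpha$ and $A$ in two cases: when $d$ is fixed and $q$ is large, and when $d$ is large and $q$ is arbitrary. Only finitely many pairs $(g,r)$ give the same $d$, so this will prove Proposition \ref{curve}.

Let $n_j$ be the number of places of degree $j$. Let $\chi$ be a character of $\Pic(C)$ of finite order that is nontrivial on $\Pic^0(C)$. We have
\begin{equation}\label{weil}
\Bigl|\,n_j-\frac{q^j}{j}\,\Bigr|\le4g\,q^{j/2},\qquad\Bigl|\sum_{\deg x=j}\chi(x)\Bigr|\le4g\,q^{j/2}.
\end{equation}
Indeed, by Weil's theorem \cite[Chapters 5 and 9]{Ro}, the sum
\[
\sum_{\deg x\mid j}\deg(x)\,\chi(x)^{j/\deg x}
\]
has absolute value at most $(2g-2)q^{j/2}$. The same sum for the trivial character differs from $q^j+1$ by at most $2gq^{j/2}$. In both sums, the places of degree less than $j$ contribute at most $j(g+1)q^{j/2}$. Weil's theorem also gives $h\le(1+\sqrt q)^{2g}\le q^{3g}$.

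\subsection{Large constant fields}

Fix $d$, and let $q$ be large. There are fewer than $q^g$ effective canonical divisors, and $d-1\ge g+1$. So by (\ref{weil}) there are a nonspecial place $y$ of degree $d-1$ and a place $p$ of degree one. Put $A=y+p$. Then $h^0(A)=d-g+1\ge3$.

Choose a nonconstant $f_1\in\LL(y)$ and an $f_2\in\LL(A)\setminus\LL(y)$. They show that $|A|$ has no base points. The place $p$ is the only pole of $f_2$ at which $f_1$ is regular. It is a simple pole and has degree one. Therefore $K=k(f_1,f_2)$, and $|A|$ maps $C$ birationally onto a curve $Y\subset\mathbb P^{d-g}$ of degree $d$. The divisor $\sigma A=\sigma y+\sigma p$ has the same properties, and it defines a curve $Y'$.

The lift $\varphi_A$ induces an isomorphism $\Phi$ between the two projective spaces. For a rational point $x$, the lift maps $\LL(A-x)$ onto $\LL(\sigma A-\sigma x)$. So $\Phi$ sends the image of $x$ to the image of $\sigma x$. Hence $\Phi(Y)$ and $Y'$ have at least $n_1/d$ common points. For large $q$ this exceeds $d^2$, and B\'ezout's theorem gives $\Phi(Y)=Y'$.

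Let $\alpha:C\to C'$ be the induced isomorphism. It agrees with $\sigma$ on the hyperplane sections, that is, on $|A|$. It also agrees with $\sigma$ on the rational points that lie over smooth points of $Y$. The number of remaining rational points is bounded in terms of $d$.

By (\ref{weil}), for large $q$ no nontrivial character of $\Pic(C)$ of finite order is trivial on all the rational points lying over smooth points of $Y$. So these points generate $\Pic(C)$, and $\alpha$ agrees with $\sigma$ on $\Pic(C)$.

\subsection{Large genus or large rank}

Now let $q$ be arbitrary and let $d$ be large. In this subsection all implied constants are absolute. Put $b=\lfloor d/20\rfloor$, and note that $g\le d/2+1$. By (\ref{weil}) we have $n_j\ge q^j/(2j)$ for all $j\ge b-1$.

\begin{lem}\label{generators}
There are $f_1,f_2\in K$ with $K=k(f_1,f_2)$ such that each $\dv f_i$ is a signed sum of $O(1)$ places of degree at most $b$, counted with multiplicity.
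\end{lem}

\begin{proof}
Let $S$ be the set of places of degree $b$, with at most $1000$ of them removed. Let $\chi$ be a character of finite order that is nontrivial on $\Pic^0(C)$. By (\ref{weil}), the average of $\chi$ over $S$ has absolute value at most $q^{-b/3}$. Moreover
\[
h\,q^{-200b/3}\le q^{3g-200b/3}<1 .
\]
By orthogonality of characters, every class of degree $200b$ is therefore a sum of $200$ places of $S$. So every divisor of degree zero is equivalent to a signed sum of $400$ places of $S$.

Choose distinct places $y_0,y_2,y_4$ of degree $b$ and $y_1,y_3,y_5$ of degree $b-1$. Applying the above twice, we find functions with
\[
\dv f_1=y_0+y_1-y_2-y_3+D_1,\qquad\dv f_2=y_0-y_1-y_4+y_5+D_2 .
\]
Here $D_1$ and $D_2$ are such signed sums, and their supports avoid each other and all the $y_i$.

The only common zero of $f_1$ and $f_2$ is $y_0$, and it is simple. So $y_0$ is the only place of $K$ above its restriction to $k(f_1,f_2)$, and it has ramification index one. Hence $[K:k(f_1,f_2)]$ divides $b$. Likewise $y_1$ is the only zero of $f_1$ that is a pole of $f_2$, so this degree divides $b-1$. Therefore it equals one.
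\end{proof}

For $f\in\{f_1,f_2\}$ choose a path of divisors
\begin{equation}\label{path}
0=P_0,\ P_1,\ \dots,\ P_l=\dv f,\qquad0\le\deg P_i\le2b,
\end{equation}
by adding the signed terms of $\dv f$ one at a time. To stay within the bounds, add a positive term when the degree is less than $b$ and one remains, and a negative term otherwise. Let $\Pi$ be the set of all divisors on the two paths. It has $O(1)$ elements.

\begin{lem}\label{base}
There are an effective divisor $A$ of degree $d$ and a set $Z$ of at least $q^b/d$ places of degree $b+1$, disjoint from $A$, such that:
\begin{enumerate}
\item $A-x-y$ is nonspecial for all places $x,y$ of degree at most $b$;
\item $A-P-z$ is nonspecial for all $P\in\Pi$ and $z\in Z$;
\item $|A|$ has no base points.
\end{enumerate}
\end{lem}

\begin{proof}
We first show that for $d-3b-1\le e\le d$, the proportion of special classes of degree $e$ is at most $q^{-6b}$. The number of these classes is at most the number $a$ of effective divisors of degree $2g-2-e$.

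We have $2g-2-e\le3b+1<e+1$. So adding places of degree $e+1$ to these $a$ divisors produces $a\,n_{e+1}$ distinct effective divisors of degree $2g-1$. There are at most $hq^g$ effective divisors of that degree. Hence
\[
a/h\ \le\ 2(e+1)\,q^{g-e-1}\ \le\ 2(d+1)\,q^{1-7b}\ \le\ q^{-6b}.
\]

By (\ref{weil}) there are at most $q^{2b}$ places of degree at most $b$. So (1) fails for a proportion at most $q^{-2b}$ of the classes of degree $d$. The proportion of classes for which (2) fails at more than half of the places $z$ of degree $b+1$ is at most $2\,\#\Pi\,q^{-6b}$.

Choose a class outside both sets, and an effective divisor $A$ in it. Let $Z$ consist of the places of degree $b+1$ that satisfy (2) and do not occur in $A$. Then $\#Z\ge n_{b+1}/2-20\ge q^b/d$.

Suppose that $|A|$ has a base divisor $F\ne0$. Since $A$ is nonspecial by (1), the divisor $A-F$ is special with $h^0(A-F)=d-g+1$. Clifford's theorem gives $\deg F\le2g-d\le2$. Then $A-x$ is special for a place $x$ of degree at most two, contrary to (1).
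\end{proof}

Let $\varphi$ be the lift of $\sigma$ on $\LL(A)$ with $\varphi(1)=1$. It is semilinear over an isomorphism $\beta:k\to k'$.

For $z\in Z$ and $P\in\Pi$, evaluation at $z$ maps $\LL(A-P)$ onto $\kappa(z)$, by Lemma \ref{base}(2). Its kernel is $\LL(A-P-z)$, which any lift maps onto $\LL(\sigma A-\sigma P-\sigma z)$. So any lift on $\LL(A-P)$ induces a semilinear bijection $\kappa(z)\to\kappa(\sigma z)$. Let $\lambda_z$ be the one induced by $\varphi$:
\[
\varphi(s)(\sigma z)=\lambda_z(s(z)),\qquad s\in\LL(A).
\]
The next lemma computes the holonomy along the paths (\ref{path}).

\begin{lem}\label{holonomy}
For $f\in\{f_1,f_2\}$ there is an $f'\in K'$ with $\dv f'=\sigma\dv f$ such that
\[
\lambda_z(f(z)\,a)=f'(\sigma z)\,\lambda_z(a)\qquad\mbox{for all }z\in Z,\ a\in\kappa(z).
\]
\end{lem}

\begin{proof}
Each $A-P_i$ has degree at most $d$ and satisfies $h^0\ge3$, so Corollary \ref{lift} applies to it. Of two consecutive spaces $\LL(A-P_i)$ and $\LL(A-P_{i+1})$, one contains the other. Start from $\varphi_0=\varphi$. By uniqueness we can choose lifts $\varphi_i$ on $\LL(A-P_i)$ so that consecutive ones agree on the smaller space. The smaller space surjects onto $\kappa(z)$. Therefore all the $\varphi_i$ induce the same map $\lambda_z$, for every $z\in Z$.

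At the end of the path we have $\LL(A-\dv f)=f\LL(A)$. For any $f'$ with divisor $\sigma\dv f$, the map $fs\mapsto f'\varphi(s)$ is a lift on this space. Rescale $f'$ so that this lift is $\varphi_l$. Evaluating at $\sigma z$ gives the identity.
\end{proof}

We can now construct $\alpha$. For a polynomial $Q\in k[X_1,X_2]$, let $Q^\beta$ be obtained by applying $\beta$ to its coefficients. Since $\lambda_z(1)=1$, Lemma \ref{holonomy} gives
\begin{equation}\label{poly}
\lambda_z\bigl(Q(f_1,f_2)(z)\,a\bigr)=Q^\beta(f_1',f_2')(\sigma z)\,\lambda_z(a),\qquad z\in Z .
\end{equation}

Let $Q_0$ be the irreducible relation between $f_1$ and $f_2$. The functions $f_i$ and $f_i'$ have degree $O(d)$, so $Q_0^\beta(f_1',f_2')$ has degree $O(d^2)$. By (\ref{poly}) it vanishes at $q^b/d$ places at least. So it is zero.

Hence $\beta$ extends to an embedding $\alpha:K\to K'$ with $\alpha(f_i)=f_i'$. It is an isomorphism, because $\deg f_1'=\deg f_1$. We write $\alpha$ also for the corresponding isomorphism $C\to C'$.

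Some partial derivative of $Q_0$ is nonzero at $(f_1,f_2)$, and this function has $O(d^2)$ zeros. At every other $z\in Z$, the local ring of $C$ is a localization of $k[f_1,f_2]$. For such $z$, write $s\in\LL(A)$ as a quotient of two polynomials in $f_1,f_2$ with denominator nonzero at $z$. Then (\ref{poly}) gives
\[
\varphi(s)(\sigma z)=\lambda_z(s(z))=\alpha(s)(\sigma z).
\]
The function $\varphi(s)-\alpha(s)$ has degree at most $2d$, so it is zero.

Thus $\sigma\dv s=\alpha\dv s$ for all nonzero $s\in\LL(A)$. Since $|A|$ has no base points, $-A$ is the minimum of the divisors $\dv s$. Hence $\sigma A=\alpha A$, and $\sigma$ agrees with $\alpha$ on $|A|$.

Finally, let $x$ be a place of degree at most $b$, and put $y=\alpha^{-1}\sigma x$. Every member of $|A|$ that contains $x$ also contains $y$. If $y\ne x$, then $h^0(A-x-y)=h^0(A-x)$, contrary to Lemma \ref{base}(1). So $\sigma x=\alpha x$. By (\ref{weil}), the places of degrees $b-1$ and $b$ generate $\Pic(C)$. Therefore $\sigma$ agrees with $\alpha$ on $\Pic(C)$.

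Together with Lemma \ref{upgrade}, this completes the proof of Proposition \ref{curve}. \qed

\section{Proof of the main theorem}

\subsection{Cusp forms}

A function $f$ on $\B_j(C)$ is \emph{cuspidal} if
\[
\sum_G\frac{f(G)\,(\delta_E*\delta_F)(G)}{\#\Aut(G)}=0
\]
for all nonzero bundles $E,F$ of total rank $j$. Up to a positive factor, this sum is the average of $f$ over $\Ext^1(F,E)$. So this is the usual condition.

Fix a line bundle $N$ of degree one. Let $\mathcal C_j$ be the space of cuspidal functions on $\B_j(C)$ that are invariant under tensoring by $N$. We use the following known facts.

\begin{enumerate}
\item[(A)] The space $\mathcal C_j$ is finite dimensional \cite{Ha}. It has a basis of eigenforms for all the $T_{x,i}$. Two eigenforms with the same eigenvalues are proportional \cite{Sh}.

\item[(B)] An eigenform in $\mathcal C_j$ is nonzero at some bundle having a flag of type $(\omega^{j-1},\dots,\omega,\OO)$. This is the nonvanishing of its first Whittaker coefficient \cite{Sh}, \cite{Si}; see \cite{FGKV} for the formulation in terms of bundles.

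\item[(C)] Fix a prime $\ell\nmid q$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. To an eigenform in $\mathcal C_j$ there corresponds an irreducible $\ell$-adic local system of rank $j$ on $C$, pure of weight zero. Its characteristic polynomial of Frobenius at $x$ and the Hecke eigenvalues at $x$ determine each other \cite{La}.
\end{enumerate}

The next lemma is a standard consequence of these facts and of \cite{De}. Compare Deligne's argument in \cite{EK}.

\begin{lem}\label{separate}
For all but finitely many triples $(q,g,r)$ the following holds for every $j\le r$. If two eigenforms in $\mathcal C_j$ have the same eigenvalues at all places of degree at most $d-g$, then they are proportional.
\end{lem}

\begin{proof}
Let $m_0$ be the least positive integer with $q^{m_0/2}>4gr^2$. We have $d-g=\max(r,g-2)$. So, outside finitely many triples, either $m_0=1$ or $3m_0\le d-g$. Assume this.

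Let $\rho$ and $\rho'$ be the two local systems. Over $\bar k$ the system $\rho$ is a sum of $t$ distinct irreducible systems, cyclically permuted by Frobenius, where $t$ divides $j$. Frobenius acts on $\Hom_{\bar k}(\rho,\rho)$ with the $t$-th roots of unity as eigenvalues. Moreover $\rho\otimes\zeta^{\deg}\cong\rho$ whenever $\zeta^t=1$.

Let $m$ be a multiple of $t$ with $m_0\le m\le d-g$. The traces of $\rho$ and $\rho'$ agree on $C(\FF_{q^m})$. The groups $H^1$ of $\rho^\vee\otimes\rho$ and $\rho^\vee\otimes\rho'$ over $\bar k$ have dimension at most $2gr^2$, and they are pure of weight one \cite{De}. The trace formula gives
\[
\sum_{C(\FF_{q^m})}\overline{\tr\rho}\,\tr\rho'=\sum_{C(\FF_{q^m})}|\tr\rho|^2\ \ge\ t(1+q^m)-2gr^2q^{m/2}\ >\ 2gr^2q^{m/2}.
\]
If $\Hom_{\bar k}(\rho,\rho')$ were zero, the left side would be at most $2gr^2q^{m/2}$ in absolute value. So $\rho'\cong\rho\otimes\zeta^{\deg}$ for some $\zeta$. The common trace is not identically zero on $C(\FF_{q^m})$, so $\zeta^m=1$.

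If $t\ge m_0$, take $m=t$. Otherwise take two consecutive multiples of $t$ in $[m_0,3m_0]$. In both cases $\zeta^t=1$. So $\rho'\cong\rho$, and (A) applies.
\end{proof}

\subsection{The conclusion of the proof}

\begin{prop}\label{identity}
Let $(\tau,\sigma)$ be a normalized Hecke isomorphism in rank $r$ from $C$ to itself, with $\sigma$ trivial on $\Pic(C)$. Assume that for every $j\le r$, two eigenforms in $\mathcal C_j$ are proportional if their eigenvalues agree at the places fixed by $\sigma$. Then $\tau$ is the identity.
\end{prop}

\begin{proof}
We use induction on $r$. The case $r=1$ holds by definition. Let $r\ge2$.

By induction, the maps $\tau^\pm$ of Proposition \ref{descent} are identities. So $\tau_*$ fixes every product $\delta_E*\delta_F$. The map $\tau$ fixes the steep bundles. By Lemma \ref{first}(3) it therefore preserves the degree and the order of the automorphism group. It also commutes with tensoring by $N$. Hence it acts on $\mathcal C_r$.

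We claim that $\tau$ fixes every bundle $G$ having a flag $G_\bullet$ of type $(\omega^{r-1},\dots,\omega,\OO)$. Since $H^1(\omega^s)=0$ for $s\ge2$, such a bundle is determined by the classes
\[
e_i\in H^1(\omega)=k,\qquad 1\le i<r,
\]
of the extensions $G_{i+1}/G_{i-1}$. By rescaling, its isomorphism class depends only on the set of $i$ with $e_i=0$.

We have $e_i=0$ if and only if $G$ has a flag whose type is obtained by interchanging the $i$-th and $(i+1)$-st terms. One direction is clear. For the other, note that $G_\bullet$ is the Harder--Narasimhan filtration. So the second flag must agree with it in every rank other than $i$. In rank $i$ it then gives a splitting of $G_{i+1}/G_{i-1}$. Since $\tau$ preserves types of flags, the claim follows.

Let $f\in\mathcal C_r$ be an eigenform. Then $f\circ\tau$ is an eigenform, whose eigenvalues at $x$ are those of $f$ at $\sigma x$. By assumption $f\circ\tau$ is proportional to $f$. By the claim and (B), it equals $f$. So every element of $\mathcal C_r$ is invariant under $\tau$.

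Now let $E$ be any bundle of rank $r$. The function $\delta_E-\delta_{\tau E}$ is cuspidal, because $\tau_*$ fixes all products and $\#\Aut(\tau E)=\#\Aut(E)$. Hence
\[
f=\sum_{m\in\mathbb Z}\bigl(\delta_{E\otimes N^m}-\delta_{\tau E\otimes N^m}\bigr)
\]
lies in $\mathcal C_r$. If $\tau E\ne E$, then $f(E)=1$ and $f(\tau E)=-1$. This contradicts the invariance of $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal E$ be the union of the finite sets excluded in Proposition \ref{curve} and Lemma \ref{separate}. Take $M$ from Proposition \ref{normalize} and $\alpha$ from Proposition \ref{curve}. The maps
\[
E\longmapsto\alpha^*(\tau E\otimes M^{-1}),\qquad x\longmapsto\alpha^{-1}\sigma x
\]
form a normalized Hecke isomorphism from $C$ to itself. It is trivial on $\Pic(C)$, and it fixes the places of degree at most $d-g=\max(r,g-2)$. By Lemma \ref{separate} and Proposition \ref{identity}, it fixes every bundle.
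\end{proof}

Theorem \ref{torelli} follows by taking $r=2$, since there are only finitely many curves with given $q$ and $g$.

\section{Hall numbers}

\begin{proof}[Proof of Theorem \ref{hall}]
Let $\theta$ be the given bijection. The following notions are expressed by Hall numbers, so $\theta$ preserves them.
\begin{itemize}
\item The zero sheaf has exactly one subsheaf, and the sheaves $\kappa(x)$ are those with exactly two. This gives a bijection $\sigma:|C|\to|C'|$.
\item The vector bundles are the sheaves that contain no $\kappa(x)$.
\item The rank of a bundle is the greatest length of a filtration whose quotients are nonzero bundles.
\item Among the sheaves of length $i$ supported at $x$, the sheaf $\kappa(x)^{\oplus i}$ is the only one with the greatest number of simple subsheaves.
\end{itemize}
Hence $(\theta,\sigma)$ is a Hecke isomorphism in every rank.

For all large $r$ we have $(q,g,r)\notin\mathcal E$. So Theorem \ref{main} gives an isomorphism $\alpha_r:C\to C'$ that agrees with $\sigma$ on the places of degree at most $r$. There are only finitely many isomorphisms $C\to C'$. One of them, say $\alpha$, therefore agrees with $\sigma$ on all places.

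In rank one we have $\theta(L(x))=\theta(L)(\sigma x)$. So $\theta(L)=\alpha_*L\otimes M$, where $M=\theta(\OO)$. Compose $\theta$ with the inverse of $E\mapsto\alpha_*E\otimes M$. We may then assume that $C'=C$, that $\sigma$ is the identity, and that $\theta$ fixes every line bundle.

The linear extension of $\theta$ is an automorphism of the Hall algebra of coherent sheaves. By (\ref{steep}), $\theta$ is normalized in every rank. By (A) and Proposition \ref{identity}, it fixes every vector bundle.

The Hall algebra of torsion sheaves is generated by the classes of the sheaves $\kappa(x)^{\oplus i}$ \cite[Chapter II]{Ma}. So $\theta$ fixes every torsion sheaf. Finally, every coherent sheaf has the form $T\oplus E$ with $T$ torsion and $E$ a bundle. It is the only sheaf that contains $T$ with quotient $E$. Hence $\theta$ fixes it as well.
\end{proof}

\end{document}
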